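\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Rooted}{\mathsf{Rooted}}
\newcommand{\Blocked}{\mathsf{Blocked}}

\title{Fault-Tolerant Distance Preservers:\\ Optimal Size for Any Constant Number of Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case size of \emph{multi-source fault-tolerant distance preservers}. Given an unweighted $n$-vertex graph $G=(V,E)$ and sources $S\subseteq V$, such a preserver is a subgraph that retains all $S\times V$ distances after any $f$ vertices or edges fail.

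A lower bound of $\Omega(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ edges has been known since 2015, but it was matched only for $f\le2$. Parter and Petruschka recently matched it up to logarithmic factors in the \emph{color fault} model, where the possible fault sets are the classes of a given coloring. For arbitrary faults, the best upper bound remained $O(n^{2-1/2^f}|S|^{1/2^f})$. We show the following for every constant $f$:
\begin{itemize}
\item Every directed or undirected graph has a preserver with $O(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ edges against arbitrary sets of $f$ faults. This is optimal up to a constant factor.
\item The bound holds for \emph{every} inclusion-minimal preserver, so greedy edge deletion attains it in deterministic polynomial time.
\end{itemize}
The main tool is an isolation lemma for distances: the number of terminals that can be made the unique closest one, at distance at most $D$, by deleting $f$ edges is only \emph{linear} in $D$. Applications include tight bounds for several failing colors and sparser fault-tolerant $+2$ spanners.
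\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple unweighted graph on $n$ vertices, directed or undirected, and let $S\subseteq V$ be a nonempty set of sources. One BFS tree per source preserves all $S\times V$ distances. Parter and Peleg~\cite{PP13} asked how many edges are needed if the distances must also be preserved after failures. The resulting structures are known as fault-tolerant (FT) BFS structures, or multi-source FT distance preservers.

\begin{definition}
A subgraph $H=(V,E')$ of $G$ is an \emph{$f$-FT $S\times V$ distance preserver} if
\[
\dist_{H-F}(s,v)=\dist_{G-F}(s,v)
\]
for all $s\in S$, $v\in V$ and $F\subseteq V\cup E$ with $|F|\le f$. (The distance is $\infty$ if an endpoint fails.) It is \emph{minimal} if deleting any edge of $H$ destroys this property.
\end{definition}

Parter~\cite{Par15} proved that, for every constant $f$, some undirected graphs require $\Omega(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ edges, even if only edges fail. Matching upper bounds are known for $f=1$~\cite{PP13} and $f=2$~\cite{Par15,GK17}. For $f\ge3$, the first subquadratic bound was $\tilde O(n^{2-1/2^f}|S|^{1/2^f})$, by Bodwin, Grandoni, Parter and Vassilevska Williams~\cite{BGPW17}; see also Bodwin and Parter~\cite{BP23}. This exponent has not been improved since. For one source and three faults, the answer was known to lie between $n^{7/4}$ and $n^{15/8}$.

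The work closest to ours is by Parter and Petruschka~\cite{PP26}, who describe this gap as a major open problem. They close it, up to logarithmic factors, in the \emph{color fault-tolerant} (CFT) model. There the vertices or edges are partitioned into color classes of size at most $f$, and a single class fails. They prove an upper bound of $\tilde O(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ edges and a matching lower bound, and give a conditionally optimal construction algorithm for undirected graphs. Their upper bound relies on the fact that one faulty element determines all the others.

\paragraph{Main Results.}
We show that no correlation between the faults is needed, and neither are the logarithmic factors.

\begin{theorem}\label{thm:main}
Let $f\ge1$. Every minimal $f$-FT $S\times V$ distance preserver of a directed or undirected unweighted $n$-vertex graph has at most
\[
2^{O(f^4)}\cdot n^{2-\frac1{f+1}}\cdot|S|^{\frac1{f+1}}
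\]
edges. Such a preserver can be computed deterministically in $n^{O(f)}$ time.
\end{theorem}

Together with~\cite{Par15}, this shows that the worst-case size is $\Theta(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ for every constant $f$ and every number of sources. An $f$-FT preserver is also a CFT preserver for every coloring with classes of size at most $f$. So for constant class size, Theorem~\ref{thm:main} contains the size bound of~\cite{PP26}.

The proof rests on the following statement, which may be of independent interest.

\begin{theorem}[Special case of Lemma~\ref{lem:isolation}]\label{thm:isolation}
Let $s,t_1,\dots,t_N$ be vertices of a directed graph with nonnegative integer edge lengths. Suppose that for each $j$ there is a set of at most $f$ edges after whose deletion $t_j$ is at distance at most $D$ from $s$, and is strictly closer to $s$ than every other $t_i$. Then $N\le 2^{O(f^3)}(D+1)$.
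\end{theorem}

In unweighted graphs, branching on the edges of shortest paths gives $N=O(D^f)$; compare~\cite{Par15}. When all lengths are zero, Theorem~\ref{thm:isolation} becomes the \emph{anti-isolation lemma} for reachability~\cite{PW18}, for which the bound $2^f$ is known~\cite{HSW25}.

\paragraph{Other FT Preservers.}
Appendix~\ref{app:other} gives three applications, each for a constant number of faults. The first is a tight bound for CFT preservers under several failing colors. The second is an $f$-FT $+2$ spanner with $O(n^{2-\frac1{f+2}})$ edges, improving the bound $\tilde O(n^{2-\frac1{2^f+1}})$ that follows from~\cite{BGPW17}. The third is a bound of $O(|S|Dn)$ edges for preserving only the distances that are at most $D$.

\paragraph{Concluding Remarks.}
Our improvement concerns size, and not running time. The algorithms of~\cite{BGPW17} and~\cite{PP26} are much faster than $n^{O(f)}$, and we do not know how to attain the optimal size for arbitrary faults in time $g(f)\cdot n^{O(1)}$. Also, the factor $2^{O(f^4)}$ makes Theorem~\ref{thm:main} nontrivial only for $f$ up to about $(\log(n/|S|))^{1/5}$. The CFT bound of~\cite{PP26} has a much better dependence on the class size.

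\section{Preliminaries}

Throughout, $f\ge1$ is fixed, $k:=f+1$, and $\sigma:=|S|$.

A \emph{network} $\Net$ is a finite directed multigraph with edge lengths $w(e)\ge0$ and a \emph{sink} $t$ that has no outgoing edges. Paths are simple, while walks need not be. The length of a walk $W$ is $|W|$, and $P[u,v]$ is the subpath of $P$ from $u$ to $v$. A walk \emph{meets} an edge set if it uses one of its edges, and \emph{avoids} it otherwise. For a nonnegative function $y$ on the edges, $y(W)$ is the sum of $y$ along $W$, and $\|y\|:=\sum_e y(e)$.

To break ties, number the edges $1,2,\dots$, and compare paths first by length and then by the sum of $2^{\text{number}(e)}$ over their edges. The least path between two vertices is called \emph{canonical}. Subpaths of canonical paths are canonical, and a canonical path stays canonical in any subgraph that contains it. Hence:

\begin{observation}\label{obs:ties}
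Let $P$ and $P'$ be canonical $u\rightsquigarrow v$ paths in $\Net-F$ and $\Net-F'$, respectively. If $P$ avoids $F'$ and $P'$ avoids $F$, then $P=P'$.
\end{observation}

We also need the following form of minimum-cost flow duality.

\begin{lemma}\label{lem:flow}
Let $X$ be a set of non-sink vertices with values $\tau(x)\in\mathbb R$. Define the \emph{profit} of a path $D$ from $x\in X$ to $t$ as $\tau(x)-|D|$. The maximum total profit of an edge-disjoint collection of such paths equals the minimum of $\|y\|$ over all $y\ge0$ satisfying $|D|+y(D)\ge\tau(x)$ for every such path.
\end{lemma}
\begin{proof}
The minimum is the LP dual of fractional path packing with unit edge capacities. Add a super-source with an uncapacitated edge of cost $-\tau(x)$ to each $x\in X$. The packing problem becomes a minimum-cost flow problem, so it has an integral optimum. Cycles in this flow have nonnegative cost and can be discarded.
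\end{proof}

\section{Size of Multi-Source FT Distance Preservers}

In this section we state the isolation lemma in its general form and derive Theorem~\ref{thm:main} from it. The lemma itself is proved in Section~\ref{sec:isolation}.

\subsection{Framework and Overview}

As in~\cite{PP13} and subsequent work, we charge each edge to a target $t$ and bound the number of last edges of replacement paths into $t$. We use minimality in one way: each charged edge is \emph{strictly} better than all other edges into $t$ under some fault set. The margin by which it wins is the quantity that we track.

\begin{definition}[System]\label{def:system}
An \emph{$f$-system} in a network $\Net$ is a finite set $J$ of \emph{members}. Each $j\in J$ has a path $P_j$ from a \emph{start} $s_j\ne t$ to $t$ with last edge $e_j$, a set $F_j$ of at most $f$ edges, and a \emph{gap} $\gamma_j>0$. Writing $F_j^+:=F_j\cup\{e_j\}$, we require:
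\begin{enumerate}[label=\textbf{(S\arabic*)},itemsep=0pt]
\item The edges $e_j$ are distinct, and $P_j$ avoids $F_j$.
\item The path $P_j-e_j$ is canonical in $\Net-F_j$.
\item Every $s_j\rightsquigarrow t$ walk that avoids $F_j^+$ has length at least $|P_j|+\gamma_j$.
\end{enumerate}
\end{definition}

For a vertex $v$ on $P_j$, let $d_j(v):=|P_j[v,t]|$ and $\tau_j(v):=d_j(v)+\gamma_j$. For $A\subseteq J$, let $\gamma(A):=\sum_{j\in A}\gamma_j$. We denote the union of the paths of $J$ by $U(J)$. Prepending $P_j[s_j,v]$ to a walk and applying (S3) gives the following.

\begin{observation}[Cheap exits]\label{obs:cheap}
Let $v\ne t$ lie on $P_j$. Every $v\rightsquigarrow t$ walk shorter than $\tau_j(v)$ meets $F_j^+$. In particular, if $v$ also lies on $P_i$, where $i\ne j$ and $d_i(v)<\tau_j(v)$, then $P_i[v,t]$ meets $F_j$.
\end{observation}

Consequently, we may discard members and replace each remaining path by a suffix with at least one edge, keeping the fault sets and gaps. The result is again an $f$-system, which we call a \emph{restriction}.

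A nonempty system is \emph{rooted} at $r$ if all its paths start at $r$. Its \emph{window} is
\[
\Delta(J):=\max_{j\in J}\tau_j(r)-\dist_{U(J)}(r,t).
\]
Note that $\gamma_j\le\Delta(J)$ for all $j$. By the triangle inequality, a rooted restriction of a rooted system has no larger window.

For an arbitrary system, a \emph{blocker} is a function $y\ge0$ on the edges such that $|W|+y(W)\ge\tau_j(s_j)$ for every member $j$ and every $s_j\rightsquigarrow t$ walk $W$ in $U(J)$.

\begin{lemma}[Isolation Lemma]\label{lem:isolation}
There is $C=2^{O(f^3)}$, $C\ge1$, such that for every $f$-system $J$:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $J$ is rooted, then $\gamma(J)\le C\cdot\Delta(J)$.
\item If $y$ is a blocker for $J$, then $\gamma(J)\le C\cdot\|y\|$.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:isolation} follows from (a). Join each terminal to a new sink by an edge of length zero, take canonical paths, and set all gaps to $1$. The window is at most $D+1$.

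\paragraph{Levels.}
Suppose that $N$ edges are charged to $t$. They form a system with total gap $N$. We cut all paths at a distance $L'$ from $t$. By Lemma~\ref{lem:isolation}(b) and flow duality, there are edge-disjoint paths from the cut points to $t$ with total profit $\Omega_f(N)$. If $L'$ is large enough, the graph has no room for many disjoint paths that are as long as the original suffixes. Most of the profit therefore comes from shortcuts that run through a fault of their own member.

We replace each such shortcut by a single edge, and treat its profit as the new gap. This yields a system with total gap $\Omega_f(N)$ and \emph{one fault fewer}, while the distance scale grows by a factor of $O_f(n/N)$. After $f$ levels no faults remain, so each source supports only one member. This gives $N=O_f(\sigma(n/N)^f)$, as required.

The geometric sequence of scales follows~\cite{PP26}. Eliminating one fault per round follows~\cite{BGPW17}, and computing a flow in each round is inspired by the reachability preservers of Baswana, Choudhary and Roditty~\cite{BCR18}. The new ingredients are the isolation lemma and the accumulation of gaps from level to level.

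\subsection{From Preservers to Systems}

Let $0\le f'\le f$, and let $L$ be a positive integer. An \emph{$(f',L)$-system} is an $f'$-system with three further properties:
\begin{itemize}[itemsep=0pt]
\item The network edges that do not enter $t$ have lengths in $\{0,1\}$, and total length at most $n$.
\item There are at most $\sigma$ distinct starts.
\item Every member satisfies $w(e_j)+\gamma_j=L$.
\end{itemize}

\begin{lemma}\label{lem:reduction}
The edges of a minimal $f$-FT $S\times V$ distance preserver $H$ can be partitioned into sets $E_t$, $t\in V$, with the following property. For each $t$ we have $|E_t|\le n$, and there is an $(f,1)$-system with $|E_t|$ members, all of gap $1$.
\end{lemma}
\begin{proof}
For each edge $e$ of $H$, minimality gives $s\in S$, $v\in V$ and a set $F$ of at most $f$ faults with $\dist_{H-F}(s,v)<\dist_{H-F-e}(s,v)$. A shortest $s\rightsquigarrow v$ path in $H-F$ traverses $e$, say from $u$ to $t$. Then
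\begin{equation}\label{eq:witness}
\dist_{H-F}(s,t)<\dist_{H-F-e}(s,t),
\end{equation}
since otherwise we could reroute the prefix ending at $t$ around $e$. Put $e$ in $E_t$. As $H$ is simple, $|E_t|\le n$.

Fix $t$, and build a network with sink $t$. Represent each vertex $v\ne t$ by an edge $(v^-,v^+)$ of length $1$. All other edges have length $0$:
\begin{itemize}[itemsep=0pt]
\item An edge of $H$ from $u$ to $t$ is represented by $(u^+,t)$. Directed edges leaving $t$ are omitted.
\item A directed edge $(u,v)$ with $u,v\neq t$ is represented by $(u^+,v^-)$.
\item An undirected edge $\{u,v\}$ with $u,v\ne t$ is represented by an edge $(a,b)$ between two new vertices. We add edges from $u^+,v^+$ to $a$, and from $b$ to $u^-,v^-$.
\end{itemize}
If $t\notin F$ and $s\ne t$, then after deleting the representatives of $F$, the distance from $s^-$ to $t$ is $\dist_{H-F}(s,t)$.

Create one member for each $e=(u,t)\in E_t$, using the pair $s,F$ from~\eqref{eq:witness}. Its faults are the representatives of $F$. Its path is the canonical $s^-\rightsquigarrow u^+$ path avoiding them, followed by $(u^+,t)$. By~\eqref{eq:witness}, this path has length $\dist_{H-F}(s,t)$, and (S3) holds with gap $1$.
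\end{proof}

\subsection{Eliminating One Fault}

Let $C$ be the constant of Lemma~\ref{lem:isolation}, and put $B:=2kC(2k+1)$.

\begin{lemma}\label{lem:level}
Let $J$ be an $(f',L)$-system with $1\le f'\le f$ and total gap $\Gamma>0$. Let
\[
L':=L+\left\lceil 4kC\,nL/\Gamma\right\rceil .
\]
Then either $\Gamma\le4kC\sigma L'$, or there is an $(f'-1,L')$-system with total gap at least $\Gamma/B$.
\end{lemma}
\begin{proof}
Assume $\Gamma>4kC\sigma L'$. Along $P_j-e_j$, the value $\tau_j$ is an integer that decreases by $0$ or $1$ at each step and ends at $L$. Let $x_j$ be the first vertex of $P_j$ with $\tau_j(x_j)\le L'$. Then $x_j\ne t$, and either $\tau_j(x_j)=L'$ or $x_j=s_j$.

\paragraph{Step 1: Finding disjoint exits.}
For each cut point $x$, choose one member $j$ with $x_j=x$ that maximizes $\tau_j(x)$, and set $\tau(x):=\tau_j(x)$. Every $y$ that is feasible in Lemma~\ref{lem:flow} is a blocker for the restriction to the paths $P_j[x_j,t]$. By Lemmas~\ref{lem:flow} and~\ref{lem:isolation}(b), there are edge-disjoint paths from the cut points to $t$ with total profit at least $\Gamma/C$. We may assume that all their profits are positive.

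Each of these paths that starts at $x$ meets $F_j^+$, where $j$ is the member chosen for $x$ (Observation~\ref{obs:cheap}). So at most $k$ of them start at $x$, and we keep only the most profitable one. We now have a set of members with distinct cut points, and edge-disjoint $x_j\rightsquigarrow t$ paths $D_j$. Their profits $p_j:=\tau_j(x_j)-|D_j|$ lie in $(0,L']$ and sum to at least $\Gamma/(kC)$.

\paragraph{Step 2: Keeping the exits that contain a fault.}
First discard the members with $\tau_j(x_j)<L'$. They have $x_j=s_j$, so there are at most $\sigma$ of them. Their total profit is at most $\sigma L'<\Gamma/(4kC)$.

Next discard the members for which $D_j$ avoids $F_j$. Such a path meets $F_j^+$, so it ends with $e_j$. By (S2), $|D_j|\ge d_j(x_j)$. Therefore $p_j\le\gamma_j\le L$, and
\[
|D_j-e_j|\ge d_j(x_j)-w(e_j)=L'-L .
\]
By edge-disjointness, there are at most $n/(L'-L)$ such members. Their total profit is at most $nL/(L'-L)\le\Gamma/(4kC)$.

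The remaining members have total profit at least $\Gamma/(2kC)$.

\paragraph{Step 3: Removing conflicts.}
Say that $i\ne j$ \emph{conflict} if $D_i$ meets $F_j^+$ or $D_j$ meets $F_i^+$. Each $F_j^+$ is met by at most $k$ of the disjoint paths. Hence every subgraph of the conflict graph has average degree at most $2k$, and the graph is $(2k+1)$-colorable. Let $J'$ be a color class with total profit at least $\Gamma/B$.

\paragraph{Step 4: The new system.}
The new network consists of the prefixes $P_j[s_j,x_j]$ for $j\in J'$, the sink $t$, and new edges $e'_j=(x_j,t)$ of length $|D_j|$. Member $j$ gets the path $P_j[s_j,x_j]\circ e'_j$ and the gap $p_j$, so that $w(e'_j)+p_j=L'$. Its fault set $F'_j$ consists of the edges of $F_j$ that are present in the new network.

Conditions (S1) and (S2) are inherited. For (S3), consider an $s_j\rightsquigarrow t$ walk in the new network that avoids $F_j'$ and ends with $e'_i$, where $i\ne j$. Replace $e'_i$ by $D_i$. Since $i,j$ do not conflict, we get a walk of the same length in the old network that avoids $F_j^+$. Its length is thus at least $\tau_j(s_j)=|P_j[s_j,x_j]|+L'$, as needed.

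It remains to show that $|F'_j|\le f'-1$. By Step 2, $D_j$ contains an edge $g\in F_j$. This edge is not on $P_j$. Suppose it is on $P_i[s_i,x_i]$ for another $i\in J'$, and let $v$ be its tail. Then
\[
|D_j[v,t]|\le|D_j|<L'\le\tau_i(v).
\]
By Observation~\ref{obs:cheap}, $D_j$ meets $F_i^+$, which is a conflict. So $g$ is absent from the new network.
\end{proof}

\subsection{Size and Running Time Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t$ with $N:=|E_t|\ge1$, and let $R:=B^fn/N\ge1$. Start from the system of Lemma~\ref{lem:reduction}, and apply Lemma~\ref{lem:level} for as long as its second alternative holds, at most $f$ times. After $a$ applications we have an $(f-a,L_a)$-system with total gap $\Gamma_a\ge N/B^a$, where $L_0=1$. For $a<f$, the next scale satisfies
\[
L_{a+1}\le L_a\bigl(2+4kC\,B^an/N\bigr)\le L_a\,B^{a+1}n/N\le L_aR .
\]
If the process stops at some $a<f$, then $\Gamma_a\le4kC\sigma L_{a+1}\le B\sigma R^f$.

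Otherwise we reach a $(0,L_f)$-system. Two of its members cannot share a start, since by (S3) each of their paths would be longer than the other. Each gap is at most $L_f$, so $\Gamma_f\le\sigma L_f\le\sigma R^f$.

In both cases $N\le B^f\sigma R^f$, which rearranges to
\[
N\le B^f\cdot n^{\frac f{f+1}}\cdot\sigma^{\frac1{f+1}} .
\]
Summing over $t$ and using $B^f=2^{O(f^4)}$ gives the size bound.

To compute a minimal preserver, start with $G$ and scan the edges, deleting each edge whose removal leaves a preserver. Each test runs BFS from every source under every fault set, which takes $n^{O(f)}$ time.
\end{proof}

\section{The Isolation Lemma}\label{sec:isolation}

We prove the two parts of Lemma~\ref{lem:isolation} by a joint induction.

Given a rooted system, we choose a reference path $Q$ and cut off the initial stretch of each $P_j$ that runs along $Q$. The remaining suffixes have a blocker of norm at most $k\Delta$, so (b) for the suffixes implies (a). Conversely, (a) bounds the total gap of the paths through any one edge, and a second moment computation turns this into (b).

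The difficulty is to make this recursion terminate. We cannot delete $Q$ together with the faults on it, because the suffixes may return to $Q$ many times. Instead we keep $Q$ as a \emph{guard}, and show that each round either finds a guard with new faults or reduces the number of faults on an existing guard.

\subsection{Finding a Hub}

For a nonempty system, let $\mu$ be the probability measure $\mu(j):=\gamma_j/\gamma(J)$. Given a vertex $h\ne t$, an ordered pair $(i,j)$ of members is \emph{$h$-good} if $h$ lies on both $P_i$ and $P_j$, and $P_j[h,t]$ avoids $F_i$. We allow $i=j$. Put $c:=2^{-17k}$.

\begin{lemma}\label{lem:hub}
In every rooted $f$-system there is a vertex $h\ne t$ such that a pair drawn from $\mu\times\mu$ is $h$-good with probability at least $c$.
\end{lemma}
\begin{proof}
Let $r$ be the root. For members $j,j'$, let $g(j,j')$ be the last edge of $P_j$ that belongs to $F_{j'}$, and let $h(j,j')$ be its head. If there is no such edge, put $g(j,j'):=\bot$ and $h(j,j'):=r$. We regard $\bot$ as lying at the beginning of every path. Define
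\[
p(j,j'):=\mu\{i: g(j,j')\text{ lies on }P_i\},\qquad
q(j,j'):=\mu\{i: P_j[h(j,j'),t]\text{ meets }F_i\}.
\]
Draw $j,j'$ independently from $\mu$. We make two observations.

First, $\mathbb E[1/p]\le k$. Indeed, for fixed $j'$ there are at most $k$ possible values of $g(j,j')$. The members $j$ giving a particular value all contain it, so their measure is at most the corresponding $p$.

Second, $\Pr[q\le x]\ge x$ for all $x\in(0,1]$. To see this, fix $j$ and list the members $j'$ by the position of $g(j,j')$ on $P_j$, from latest to earliest. Then $q(j,j')$ is at most the measure of the members listed before $j'$. So every member of the shortest initial segment of measure at least $x$ has $q\le x$.

By the first observation and a geometric sum,
\[
\sum_{a=1}^{8k}2^a\Pr[p<2^{1-a}]\le\mathbb E[4/p]\le4k .
\]
Hence some $x=2^{-a}\ge2^{-8k}$ satisfies $\Pr[p<2x]\le x/2$. By the second observation,
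\[
\Pr[q\le x\text{ and }p\ge2x]\ge x/2 .
\]
By averaging, we can fix $j'$, a value $g$, and a set $X$ with $\mu(X)\ge x/(2k)$, such that every $j\in X$ has $g(j,j')=g$, $q(j,j')\le x$ and $p(j,j')\ge2x$. Let $h$ be the common value of $h(j,j')$ on $X$.

Suppose $h\ne t$. For each $j\in X$, the members $i$ such that $(i,j)$ is $h$-good have measure at least $2x-x$. The $h$-good pairs thus have probability at least $x^2/(2k)\ge c$.

If $h=t$, then $g$ lies on just one path $P_j$, so $\mu(j)\ge2x$. The pair $(j,j)$ is $r$-good and has probability at least $4x^2\ge c$.
\end{proof}

\subsection{Guards}

\begin{definition}[Guard]
A path $Q$ ending at $t$ is \emph{aligned} with member $j$ if:
\begin{enumerate}[label=\textbf{(G\arabic*)},itemsep=0pt]
\item For every vertex $v\ne t$ common to $Q$ and $P_j$, the path $Q[v,t]$ meets $F_j$.
\item If $u$ precedes $v$ on both $Q$ and $P_j$, and $Q[u,v]$ avoids $F_j$, then $P_j[u,v]=Q[u,v]$.
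\end{enumerate}
It is a \emph{guard} of a system if, for every member $j$, it is aligned with $j$, it meets $F_j$, and:
\begin{enumerate}[label=\textbf{(G\arabic*)},start=3]
\item Every edge common to $Q$ and $P_j$ is preceded on $Q$ by an edge of $F_j$.
\end{enumerate}
\end{definition}

Thus $P_j$ can use a guard only between the first and the last fault of $F_j$ on it. Alignment is preserved when $Q$ or $P_j$ is replaced by a suffix, and a guard of a system is a guard of all its restrictions. Good pairs supply aligned paths:

\begin{lemma}\label{lem:aligned}
If $(i,j)$ is $h$-good and $i\ne j$, then $Q:=P_i[h,t]$ is aligned with $j$ after $P_j$ is restricted to $P_j[h,t]$.
\end{lemma}
\begin{proof}
Let $v\ne t$ be common to $Q$ and $P_j[h,t]$. Since $P_j[v,t]$ avoids $F_i^+$, Observation~\ref{obs:cheap} gives $d_j(v)\ge\tau_i(v)>d_i(v)$. By the same observation, $Q[v,t]$ meets $F_j$. This is (G1).

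In (G2), the case $v=t$ is excluded by (G1). For $v\ne t$, both subpaths avoid $F_i\cup F_j$, so they coincide by (S2) and Observation~\ref{obs:ties}.
\end{proof}

The next lemma turns an aligned path into a guard, and provides the blocker mentioned above.

\begin{lemma}\label{lem:peel}
Let $A$ be an $f$-system rooted at $h$, and let $Q$ be an $h\rightsquigarrow t$ path aligned with all its members. Let $u_j$ be the last vertex of the longest common prefix of $P_j$ and $Q$. Then $u_j\ne t$, and the restriction $A'$ to the paths $P_j[u_j,t]$ satisfies:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $Q$ is a guard of $A'$.
\item $A'$ has a blocker $y$ with $\|y\|\le k\cdot\Delta(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (G1) at $h$, the path $Q$ meets $F_j$. So $Q\ne P_j$, and $u_j\ne t$.

(1) Only (G3) needs proof. Suppose an edge common to $P_j$ and $Q$ is not preceded on $Q$ by an edge of $F_j$, and let $v$ be its head. Then $Q[h,v]$ avoids $F_j$, so it equals $P_j[h,v]$ by (G2). The edge therefore lies before $u_j$.

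(2) Let $I:=[\dist_{U(A)}(h,t),\,\max_j\tau_j(h))$, an interval of length $\Delta(A)$. For $\theta\in I$, choose among the members with $\tau_j(h)>\theta$ one whose $u_j$ is furthest along $Q$, and call it $j(\theta)$. Break ties by a fixed order. Define
\[
y(e):=\text{the Lebesgue measure of }\{\theta\in I: e\in F_{j(\theta)}^+\}.
\]
Then $\|y\|\le k\Delta(A)$.

Let $W$ be a $u_j\rightsquigarrow t$ walk in $U(A')$, and let $\lambda$ be the length of $Q[h,u_j]\circ W$. This is a walk in $U(A)$, so $[\lambda,\tau_j(h))\subseteq I$. Take any $\theta\in[\lambda,\tau_j(h))$. By the choice of $j(\theta)$, the path $Q[h,u_j]$ is a proper prefix of $P_{j(\theta)}$, and so it avoids $F^+_{j(\theta)}$. Since $\lambda\le\theta<\tau_{j(\theta)}(h)$, condition (S3) forces $W$ to meet $F_{j(\theta)}^+$. Hence $y(W)\ge\tau_j(h)-\lambda=\tau_j(u_j)-|W|$.
\end{proof}

A \emph{guard list} of a nonempty $f$-system is a sequence of guards $Q_1,\dots,Q_\ell$ such that, for every member $j$, the sets $F_j\cap Q_1,\dots,F_j\cap Q_\ell$ are pairwise disjoint. These sets are nonempty, so $\ell\le f$. The \emph{rank} of the list is
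\[
k(f-\ell)+\sum_{a=1}^{\ell}\max_j|F_j\cap Q_a| .
\]
The rank is nonnegative, and the empty list has rank $kf$. Passing to a nonempty restriction keeps a guard list valid and does not increase its rank. The induction concerns the following two statements.
\begin{itemize}
\item $\Rooted(\rho,\alpha)$: every rooted $f$-system $J$ with a guard list of rank at most $\rho$ satisfies $\gamma(J)\le\alpha\cdot\Delta(J)$.
\item $\Blocked(\rho,\beta)$: every $f$-system $J$ with a guard list of rank at most $\rho$ satisfies $\gamma(J)\le\beta\|y\|$ for each blocker $y$.
\end{itemize}

\subsection{Bounding Rooted Systems}

\begin{lemma}\label{lem:rooted}
$\Blocked(\rho-1,\beta)$ implies $\Rooted\bigl(\rho,\ \tfrac{2k}{c}(1+k\beta)\bigr)$.
\end{lemma}
\begin{proof}
Let $J$ be rooted, with a guard list $Q_1,\dots,Q_\ell$ of rank at most $\rho$. Put $\Delta:=\Delta(J)$ and $\varepsilon:=c/(2k)$. We will find a restriction $A$, rooted at some vertex $h$, and a path $Q$ as in Lemma~\ref{lem:peel}, such that:
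\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\gamma(A)\ge\varepsilon\gamma(J)-\Delta$.
\item If $A$ is nonempty, then the system $A'$ of Lemma~\ref{lem:peel} has a guard list of rank at most $\rho-1$.
\end{enumerate}
By (ii), Lemma~\ref{lem:peel}(2) and the hypothesis, $\gamma(A)\le\beta k\Delta$. With (i), this gives $\gamma(J)\le(1+k\beta)\Delta/\varepsilon$, as claimed.

Call an edge \emph{popular} if the members whose paths use it have measure at least $\varepsilon$.

\paragraph{Case 1: Some guard $Q_a$ contains a popular edge $g$.}
Let $h$ be the head of $g$, and let $Q:=Q_a[h,t]$. Let $A$ consist of the members that use $g$, restricted to start at $h$. Then (i) holds.

For $j\in A$ we have $g\notin F_j$. So (G1) at the tail of $g$ shows that $Q$ meets $F_j$, and in particular $h\ne t$. The path $Q$ is aligned with the members of $A$, and hence is a guard of $A'$ by Lemma~\ref{lem:peel}(1). By (G3) for $Q_a$, every $j\in A$ has a fault on $Q_a$ before $g$. Therefore $|F_j\cap Q|\le|F_j\cap Q_a|-1$. Replacing $Q_a$ by $Q$ gives a guard list of $A'$ with smaller rank.

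\paragraph{Case 2: No guard contains a popular edge.}
Call a pair $(i,j)$ \emph{stale} if $P_i$ uses an edge of $F_j$ that lies on one of $Q_1,\dots,Q_\ell$. For each $j$ there are at most $f$ such edges, and none is popular. So a random pair is stale with probability at most $f\varepsilon<c/2$.

Let $h$ be given by Lemma~\ref{lem:hub}. By averaging, there is a member $i$ such that the members $j$ for which $(i,j)$ is $h$-good and not stale have measure at least $c/2$. Let $A$ consist of these members other than $i$, restricted to start at $h$. Since $\gamma_i\le\Delta$, (i) holds.

Let $Q:=P_i[h,t]$. By Lemmas~\ref{lem:aligned} and~\ref{lem:peel}(1), $Q$ is a guard of $A'$. For $j\in A$, the pair $(i,j)$ is not stale, so $F_j\cap Q$ is disjoint from all the sets $F_j\cap Q_a$. We may therefore append $Q$ to the list. This changes the rank by at most $-k+f=-1$.
\end{proof}

\subsection{Bounding Systems with a Blocker}

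\begin{lemma}\label{lem:blocked}
For $\alpha\ge1$, $\Rooted(\rho,\alpha)$ implies $\Blocked\bigl(\rho,\ (4f+16)\alpha/c\bigr)$.
\end{lemma}
\begin{proof}
Let $J$ have a guard list of rank at most $\rho$ and a blocker $y$. Let $\psi(v)$ be the distance from $v$ to $t$ in $U(J)$ under the lengths $w+y$. For $v$ on $P_j$, define the \emph{deficit}
\[
\varphi_j(v):=\tau_j(v)-\psi(v).
\]
Then $\varphi_j(s_j)\le0$ and $\varphi_j(t)=\gamma_j>0$. Along an edge $e$ of $P_j$, the deficit increases by at most $y(e)$.

The edges of $P_j$ after its last vertex of nonpositive deficit are called \emph{active} for $j$. Let $\delta_j$ be the maximum of $\varphi_j$ over the heads of these edges, so that $\delta_j\ge\gamma_j$. Put $K:=2\alpha/c$.

\begin{claim}\label{clm:load}
For every edge $e$ and every $\delta>0$, the members $j$ for which $e$ is active and $\delta_j\le\delta$ have total gap at most $K\delta$.
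\end{claim}
\begin{proof}[Proof (of claim)]
Let $J_e$ be this set of members, and assume it is nonempty. If $e$ enters $t$, then $J_e$ has one member, whose gap is at most $\delta$.

Otherwise, restrict $J_e$ to start at the head of $e$. All deficits on these suffixes lie in $(0,\delta]$. By Lemma~\ref{lem:hub} and averaging, there are a vertex $h$ and a member $i$ such that $A:=\{j\in J_e:(i,j)\text{ is $h$-good}\}$ satisfies $\gamma(A)\ge c\,\gamma(J_e)$. Note that $i\in A$. Restrict $A$ to start at $h$.

The graph $U(A)$ contains no edge of $F_i$. So every $h\rightsquigarrow t$ walk in it has length at least $d_i(h)$: this follows from (S2) if the walk ends with $e_i$, and from Observation~\ref{obs:cheap} otherwise. Hence
\[
\Delta(A)\le\max_{j\in A}\tau_j(h)-d_i(h)=\max_{j\in A}\varphi_j(h)-\varphi_i(h)+\gamma_i\le2\delta .
\]
By $\Rooted(\rho,\alpha)$, we get $c\,\gamma(J_e)\le\gamma(A)\le2\alpha\delta$.
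\end{proof}

Summing the claim over dyadic values of $\delta$ would lose a logarithmic factor. To avoid this, we charge each member only where its deficit is large.

Assign each level $\theta\in(\delta_j/2,\delta_j]$ to the first active edge of $P_j$ whose head has deficit at least $\theta$. The tail of that edge has deficit less than $\theta$. Let $z_j(e)$ be the Lebesgue measure of the levels assigned to $e$. Then
\[
0\le z_j(e)\le y(e),\qquad \sum_ez_j(e)=\delta_j/2,
\]
and $z_j(e)>0$ implies that $e$ is active for $j$ and that its head has deficit greater than $\delta_j/2$.

From now on, sums over edges range over those with $y(e)>0$. Define
\[
\omega_j:=\frac{2\gamma_j}{\delta_j},\qquad
Z(e):=\sum_j\omega_jz_j(e),\qquad
\langle i,j\rangle:=\sum_e\frac{z_i(e)z_j(e)}{y(e)} .
\]
Thus $\sum_eZ(e)=\gamma(J)$. Fix $j$. We bound the sum of $\omega_i\langle i,j\rangle$ over the members $i$ with $\delta_i\le\delta_j$, in two parts.

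\begin{itemize}
\item \emph{Comparable members: $\delta_j/2<\delta_i\le\delta_j$.} Here $\omega_i\le4\gamma_i/\delta_j$. Using $z_i(e)\le y(e)$ and Claim~\ref{clm:load} at each edge, these members contribute at most
\[
\sum_ez_j(e)\cdot\frac4{\delta_j}\cdot K\delta_j=2K\delta_j .
\]

\item \emph{Light members: $\delta_i\le\delta_j/2$.} Suppose $z_i(e)z_j(e)>0$, and let $v$ be the head of $e$. Since $e$ lies on two different paths, $v\neq t$. We have $\varphi_i(v)\le\delta_j/2<\varphi_j(v)$, and so $d_i(v)<\tau_i(v)<\tau_j(v)$. By Observation~\ref{obs:cheap}, some edge of $F_j$ lies on $P_i[v,t]$, and is therefore active for $i$.

Applying Claim~\ref{clm:load} to each edge of $F_j$, the light members with $\langle i,j\rangle>0$ have total gap at most $fK\delta_j/2$. Each contributes $\omega_i\langle i,j\rangle\le\omega_i\delta_i/2=\gamma_i$. Their total contribution is thus at most $fK\delta_j/2$.
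\end{itemize}
Combining the two parts,
\[
\sum_e\frac{Z(e)^2}{y(e)}
\le2\sum_j\omega_j\sum_{i:\,\delta_i\le\delta_j}\omega_i\langle i,j\rangle
\le2\sum_j\omega_j\Bigl(2+\frac f2\Bigr)K\delta_j
=(2f+8)K\,\gamma(J).
\]
By Cauchy--Schwarz,
\[
\gamma(J)^2=\Bigl(\sum_eZ(e)\Bigr)^2\le\|y\|\cdot(2f+8)K\,\gamma(J),
\]
which proves the lemma.
\end{proof}

\subsection{Completing the Induction}

\begin{proof}[Proof of Lemma~\ref{lem:isolation}]
Ranks are nonnegative, so $\Blocked(-1,0)$ holds vacuously. Set $\beta_{-1}:=0$, and for $\rho\ge0$ set
\[
\alpha_\rho:=\frac{2k}{c}(1+k\beta_{\rho-1}),\qquad
\beta_\rho:=\frac{4f+16}{c}\,\alpha_\rho .
\]
By Lemmas~\ref{lem:rooted} and~\ref{lem:blocked}, $\Rooted(\rho,\alpha_\rho)$ and $\Blocked(\rho,\beta_\rho)$ hold for all $\rho\ge0$. Every nonempty system has the empty guard list, of rank $kf$. So both parts of the lemma hold with $C:=\beta_{kf}$. Each of the $O(f^2)$ steps multiplies the constants by $2^{O(f)}$, and hence $C=2^{O(f^3)}$.
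\end{proof}

\appendix

\section{Other Types of FT Preservers}\label{app:other}

\subsection{Several Failing Colors}

\begin{theorem}
Fix $\kappa,\lambda\ge1$. Suppose that every color class has size at most $\kappa$ and that any $\lambda$ colors may fail. Then the worst-case size of an $S\times V$ distance preserver is
\[
\Theta\bigl(n^{2-\frac1{\kappa\lambda+1}}|S|^{\frac1{\kappa\lambda+1}}\bigr).
\]
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{thm:main} with $f=\kappa\lambda$.

For the lower bound, Parter and Petruschka~\cite{PP26} construct graphs with color classes of size at most $f$ in which tolerating one color fault requires $\Omega_f(n^{2-\frac1{f+1}}|S|^{\frac1{f+1}})$ edges. (Their theorem is stated with $\tilde\Omega$, but its proof loses only a factor depending on $f$.) Take their graph for $f=\kappa\lambda$, and split each class into at most $\lambda$ classes of size at most $\kappa$. A preserver that tolerates any $\lambda$ new colors also tolerates any one old color.
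\end{proof}

\subsection{$+2$ Spanners}

The following uses the reduction from spanners to multi-source preservers of~\cite{BGPW17}.

\begin{theorem}
For constant $f$, every undirected unweighted $n$-vertex graph $G$ has a subgraph $H$ with $O(n^{2-\frac1{f+2}})$ edges such that $\dist_{H-F}(u,v)\le\dist_{G-F}(u,v)+2$ for all $u,v\in V$ and all sets $F$ of at most $f$ faults.
\end{theorem}
\begin{proof}
Sample each vertex into $S$ independently with probability $p:=n^{-\frac{f+1}{f+2}}$. Let $H$ consist of the preserver of Theorem~\ref{thm:main}, together with all edges incident to vertices that have at most $f$ neighbors in $S$.

By Markov's inequality, applied to the waiting time for $f+1$ successes, a vertex of degree $d$ has at most $f$ sampled neighbors with probability at most $(f+1)/(pd)$. Using Jensen's inequality for the size of the preserver, the expected size of $H$ is
\[
O\bigl(n/p+n^2p^{\frac1{f+1}}\bigr)=O\bigl(n^{2-\frac1{f+2}}\bigr).
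\]

Consider a shortest $u\rightsquigarrow v$ path in $G-F$. If it is not contained in $H$, then some vertex $x$ on it has at least $f+1$ neighbors in $S$. One such neighbor $s$ is still adjacent to $x$ in $G-F$. Therefore
\[
\dist_{H-F}(u,v)\le\dist_{G-F}(s,u)+\dist_{G-F}(s,v)\le\dist_{G-F}(u,v)+2 .\qedhere
\]
\end{proof}

\subsection{Bounded Distances}

\begin{theorem}
For every $D\ge1$, every directed or undirected unweighted graph $G$ has a subgraph $H$ with $2^{O(f^3)}|S|Dn$ edges such that $\dist_{H-F}(s,v)=\dist_{G-F}(s,v)$ whenever $s\in S$, $|F|\le f$ and $\dist_{G-F}(s,v)\le D$.
\end{theorem}
\begin{proof}
Take a minimal subgraph with this property. The proof of Lemma~\ref{lem:reduction} applies unchanged, and now every path in the resulting systems has length at most $D$. For each target $t$, group the members by their start. This gives at most $|S|$ rooted systems, each with window at most $D+1$. By Lemma~\ref{lem:isolation}(a), $|E_t|\le C|S|(D+1)$.
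\end{proof}

\end{document}
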